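\documentclass[leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\wti}{\widetilde}
\newcommand{\pitem}[1]{\par\smallskip\noindent{\rm #1}\enspace}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
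\DeclareMathOperator{\Un}{U}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[Flat gerbes and character varieties]
{Flat gerbes, harmonic bundles and character varieties of K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Cheeger--Chern--Simons classes of a flat bundle extend to families, where
they become flat gerbes on the parameter space. We prove that these gerbes are
unitary when the fibre is a compact K\"ahler manifold. This extends Reznikov's
vanishing theorem for volume regulators to families. The proof rests on a
symmetry of the universal parameter space, which also constrains its Hodge
theory: for every K\"ahler group and every connected complex reductive group,
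the cohomology of the character variety is of Hodge--Tate type and splits over
$\R$. Consequently the smooth projective models of its components carry no
holomorphic forms of positive degree, and the number of semisimple
representations of a K\"ahler group over $\F_q$, in a fixed dimension, is a
polynomial in $q$ whose coefficients depend only on a Frobenius class.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{one}

A flat complex vector bundle has secondary characteristic classes with values in
$\C/\Z$. Reznikov~\cite{Re} showed that on a compact K\"ahler manifold their
imaginary parts, the volume regulators, vanish in degrees $>1$, and he deduced
Bloch's conjecture that the classes are torsion. His theorem has been extended to
canonical extensions over a divisor by Iyer--Simpson~\cite{IS1},~\cite{IS2}.

In a different direction, Dupont--Kamber~\cite{DK} defined secondary classes for
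\emph{families} of flat, and more generally foliated, bundles. These are gerbes
with connection on the parameter space, and in low degrees they are flat. Related
constructions are given in \cite{Iy}, \cite{CF} and~\cite{Ma}. In this paper we
study the flat gerbes, and the universal parameter space on which they live, when
the fibre is K\"ahler.

We now state the results. Throughout, $X$ is a closed connected manifold with base
point $x_0$ and fundamental group $\Gamma$.

\begin{definition}\label{family}
A \emph{family of flat bundles} of rank $N$ on $X$ consists of a smooth manifold
$Z$, a complex vector bundle $E\to X\times Z$ of rank $N$, and flat connections on
the bundles $E\,|\,X\times\{z\}$ depending smoothly on $z\in Z$.
\end{definition}

Let $Q$ be a polynomial with integer coefficients in the Chern polynomials,
homogeneous of degree $n+1$, and let $\xi$ be a cycle in $X$ of dimension
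$2n+1-\ell$. If $\ell<n$, integration of the secondary class of $Q$ over $\xi$
gives a flat $\ell$-gerbe
\begin{equation}\label{gerbe}
\Lambda_\xi(Q,E)\in H^\ell(Z,\C/\Z)
\end{equation}
(see \cite[Theorem~6.1]{DK} and the remarks following it). For $\ell=0$ these are
the periods of the Cheeger--Chern--Simons classes.

\begin{theorem}\label{thmA}
Let $X$ be a compact K\"ahler manifold. For every family of flat bundles on $X$
and all $Q$, $\xi$ as above with $\ell<n$, we have
\[
\Im\Lambda_\xi(Q,E)=0\quad\hbox{in }H^\ell(Z,\R).
\]
That is, the flat gerbe \eqref{gerbe} lies in $H^\ell(Z,\R/\Z)$.
\end{theorem}

The imaginary part of \eqref{gerbe} is a kind of regulator on the space of all
flat bundles. Our main theorem says that the Hodge theory of this space is as
simple as Theorem~\ref{thmA} suggests. Let $G$ be a connected complex reductive
group and put
\[
R=\Hom(\Gamma,G),\qquad M=R/\!/G .
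\]
These are affine varieties, in general singular and reducible, and their
cohomology carries Deligne's mixed Hodge structure $(W,F)$.

\begin{definition}\label{split}
A mixed Hodge structure $H$ is \emph{split Tate} if $H\otimes\R$ is a direct sum
of real Hodge structures of types $(p,p)$.
\end{definition}

\begin{theorem}\label{thmB}
Let $X$ be a compact K\"ahler manifold.
\pitem{(i)} The mixed Hodge structures on $H^*(R)$, $H^*(M)$ and $H^*_c(M)$ are
split Tate.
\pitem{(ii)} The same holds for $H^*(S)$ and $H^*_c(S)$ whenever $S\subseteq M$
is a locally closed subvariety obtained by Boolean operations from the
irreducible components of $M$, the locus of irreducible representations, and the
jump loci
\[
\{\rho\hbox{ semisimple}\mid\dim H^i(X,V_\rho)\ge k\},
\]
where $V$ is an algebraic representation of $G$.
\end{theorem}

This gives the following restrictions on fundamental groups.

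\begin{corollary}\label{corC}
Let $\Gamma$ be the fundamental group of a compact K\"ahler manifold.
\pitem{(i)} If $Y$ is a smooth projective variety birational to an irreducible
component of $M$, then $H^0(Y,\Omega^p)=0$ for all $p>0$. In particular no
component dominates a curve of positive genus, a non-zero abelian variety or a
K3 surface.
\pitem{(ii)} For each $N$ there are a finite Galois extension $L/\Q$ and integer
valued class functions $\chi_0,\dots,\chi_d$ on $\Gal(L/\Q)$ with the following
property. For almost all primes $p$ and all $q=p^a$, the number of isomorphism
classes of semisimple representations $\Gamma\to\GL_N(\F_q)$ is
\[
\sum_{j=0}^d\chi_j(\Fr_p^a)\,q^j .
\]
\end{corollary}

Nothing of this kind holds for general finitely presented groups, whose character
varieties are essentially arbitrary (Kapovich--Millson~\cite{KM}); see also
section~\ref{six}. For a Riemann surface and $G=\GL_N$, the Hodge--Tate property
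and the point count of the smooth twisted character varieties are due to
Hausel--Rodriguez-Villegas~\cite{HR}, and cell decompositions were found by
Mellit~\cite{Me}. Those arguments depend on the explicit topology of a surface.
For $N=1$ the jump loci are known to be unions of translated subtori
(Green--Lazarsfeld~\cite{GL}, Simpson~\cite{Si2}). We know of no earlier result
like Theorem~\ref{thmB} for arbitrary K\"ahler groups in higher rank.

Both theorems come from one observation. The compact real form of $G$ defines an
antiholomorphic involution $\sigma$ of $R$ and $M$. It is well known from the
work of Hitchin~\cite{Hi} and Simpson~\cite{Si1} that $\sigma$ changes the sign of
the Higgs field, so that it is part of a circle action. Hence $\sigma$ acts
trivially on cohomology. On the other hand $\sigma$ reverses the sign of the
classes $\Im\Lambda_\xi$, and it exchanges the Hodge filtration with its complex
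conjugate. The circle action is only continuous, and it is defined only on
semisimple representations, whereas a family need not consist of these. Most of
the work, in sections~\ref{two} and~\ref{three}, goes into these two points.

We do not prove that the real part of \eqref{gerbe} is torsion for $\ell>0$.
Reznikov's proof for $\ell=0$ uses Borel's theorem on the $K$-theory of number
fields, and we have no substitute for it in families.

\section{Flat gerbes and the universal family}\label{two}

In this section $X$ need not be K\"ahler. We show that $\Im\Lambda_\xi(Q,E)$ is
induced from an ordinary cohomology class on a singular parameter space.

The Chern polynomials are normalized by
$\det(1+\frac{it}{2\pi}A)=\sum_jC_j(A)t^j$, so that
\begin{equation}\label{conjQ}
Q(-A^*)=\overline{Q(A)} .
\end{equation}
Thus $\Im Q$ vanishes on the Lie algebra of $\Un(N)$. In the terminology of
\cite{DK}, the real polynomials $\Im Q$ and $\Re Q$ belong to case~I and case~II
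respectively, and they give the two parts of \eqref{gerbe}.

Let $\cP$ be the manifold of idempotent $r\times r$ complex matrices $e$ of rank
$N$. The bundle $\im e$ over $\cP$ has the connection $e\circ d$, with curvature
$F=e\,de\,de$. For the involution $s(e)=e^*$ we have $s^*F=-F^*$, hence
\[
s^*\Im Q(F)=-\Im Q(F)
\]
by \eqref{conjQ}. The map $e\mapsto\im e$ makes $\cP$ a bundle of affine spaces
over the Grassmannian, and the fixed set of $s$ is a section. So the closed form
$\Im Q(F)$, which vanishes on this section, is exact. After averaging we obtain a
real $(2n+1)$-form $\lambda$ on $\cP$ with
\begin{equation}\label{lambda}
d\lambda=\Im Q(F),\qquad s^*\lambda=-\lambda .
\end{equation}
For $r$ large the frame bundle of $\im e$ is highly connected. By the definition
in \cite[section~5]{DK}, the pull-back of $\lambda$ under a smooth map to $\cP$
therefore represents the secondary class of $\Im Q$ for the induced connection.

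For $m\ge N$ let $R_m$ be the set of maps $a\colon\Gamma\to M_m(\C)$ such that
$a(\gamma\delta)=a(\gamma)a(\delta)$ and $a(1)$ is an orthogonal projection of
rank $N$. Since $\Gamma$ is finitely presented, $R_m$ is a real algebraic set.
Let $V_{m,N}$ be the manifold of isometric embeddings $u\colon\C^N\to\C^m$. The
map $(\rho,u)\mapsto u\rho u^*$ gives a homeomorphism
\begin{equation}\label{borel}
\Hom(\Gamma,\GL_N(\C))\times_{\Un(N)}V_{m,N}\cong R_m .
\end{equation}
Define $\sigma\colon R_m\to R_m$ by $(\sigma a)(\gamma)=a(\gamma^{-1})^*$. Under
\eqref{borel} this is induced by $\rho\mapsto(\rho^*)^{-1}$ and the identity of
$V_{m,N}$.

Choose a finite good covering $\{O_1,\dots,O_k\}$ of $X$, a cocycle
$\gamma_{ij}\in\Gamma$ describing the universal covering, and smooth real functions
$\phi_i$ supported in $O_i$ with $\sum\phi_i^2=1$. For $x\in X$ and $a\in R_m$
consider the block matrix
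\[
e(x,a)=\big(\phi_i(x)\phi_j(x)\,a(\gamma_{ij})\big)_{1\le i,j\le k}.
\]
It is an idempotent of rank $N$, so we have a map $e\colon X\times R_m\to\cP$ with
$r=km$. This map is smooth in $x$, its entries are polynomial in $a$, and
\begin{equation}\label{estar}
e(x,\sigma a)=e(x,a)^* .
\end{equation}

\begin{lemma}\label{universal}
\pitem{(i)} For $a\in R_m$ the bundle with connection induced by
$e(\cdot,a)\colon X\to\cP$ is the flat bundle with fibre $\im a(1)$ and holonomy
$a$.
\pitem{(ii)} For $m$ large, any given family of flat bundles is induced by
$e\circ(1\times f)$ for a smooth map $f\colon Z\to R_m$.
\end{lemma}

\begin{proof}
(i) A section $v$ of the flat bundle is a collection of functions
$v_i\colon O_i\to\im a(1)$ with $v_i=a(\gamma_{ij})v_j$. The map
$v\mapsto(\phi_iv_i)_i$ is an isomorphism onto $\im e$. The induced connection is
$v\mapsto\sum_i\phi_i\nabla(\phi_iv)$, where $\nabla$ is the flat connection. This
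equals $\nabla v$, since $\sum\phi_i^2=1$ and $\sum\phi_i\,d\phi_i=0$.

(ii) Embed $E\,|\,\{x_0\}\times Z$ in the trivial bundle $Z\times\C^m$, and let
$f(z)$ be the holonomy at $(x_0,z)$, extended by zero on the orthogonal
complement. Parallel transport along $X$, together with (i), gives the required
isomorphism.
\end{proof}

\begin{proposition}\label{class}
For $\ell<n$ and $m$ large there is a class $v\in H^\ell(R_m,\R)$ such that
\pitem{(i)} $f^*v=\Im\Lambda_\xi(Q,E)$ for every $f$ as in
Lemma~\ref{universal}\,{\rm(ii)},
\pitem{(ii)} $\sigma^*v=-v$.
\end{proposition}

\begin{proof}
Each point of a semialgebraic set has arbitrarily small neighbourhoods which can
be contracted to that point by a Lipschitz homotopy (Shartser--Valette~\cite{SV},
Valette~\cite{Va}). Barycentric subdivision preserves Lipschitz chains. The usual
sheaf theoretic argument therefore shows that $H^*(R_m,\R)$ is computed by
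cochains on Lipschitz singular simplices.

We take $\xi$ to be a smooth singular cycle. For a Lipschitz simplex
$\tau\colon\Delta^j\to R_m$ write $e_\tau=e\circ(1\times\tau)$, a Lipschitz map
$X\times\Delta^j\to\cP$. For $j=\ell$ put
\[
c(\tau)=\int_{\xi\times\Delta^\ell}e_\tau^*\lambda .
\]
Stokes' theorem holds for Lipschitz maps, so for $j=\ell+1$ we get
\begin{equation}\label{stokes}
c(\partial\tau)=\pm\int_{\xi\times\Delta^{\ell+1}}\Im Q(e_\tau^*F).
\end{equation}
For almost all $t\in\Delta^{\ell+1}$ the map $e_\tau$ is differentiable at every
point $(x,t)$. There $e_\tau^*F$ vanishes on pairs of vectors tangent to $X$, by
Lemma~\ref{universal}\,(i). Each term of $Q(e_\tau^*F)$ thus contains at least
$n+1$ differentials of the coordinates of $\Delta^{\ell+1}$. As $\ell+1<n+1$, the
integrand in \eqref{stokes} vanishes almost everywhere, and $c$ is a cocycle. Let
$v$ be its class.

The connection induced by $e\circ(1\times f)$ is a global extension of the given
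family. Hence $\Im\Lambda_\xi(Q,E)$ is represented by the $\ell$-form
$\int_\xi(e\circ(1\times f))^*\lambda$, whose integral over a smooth simplex $\tau$
in $Z$ is $c(f\circ\tau)$. This proves (i). Finally \eqref{lambda} and
\eqref{estar} give $c(\sigma\circ\tau)=-c(\tau)$, which proves (ii).
\end{proof}

\section{Harmonic bundles and the circle action}\label{three}

From now on $X$ is K\"ahler, with complex structure $J$. Let $K\subseteq G$ be a
maximal compact subgroup and $\sigma$ the antiholomorphic involution of $G$ with
fixed group $K$. Write $\mathfrak g=\fk\oplus\fp$ with $\fp=i\fk$. The maps of $R$
and $M$ induced by $\rho\mapsto\sigma\circ\rho$ are also denoted $\sigma$. We use
the classical topologies, and write $G_\rho$ and $K_\rho$ for the centralizers of
$\rho$ in $G$ and $K$. In this section we prove the following:

\begin{theorem}\label{symmetry}
\pitem{(i)} There is a continuous action of the circle group on $M$ in which $-1$
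acts as $\sigma$.
\pitem{(ii)} The map $\sigma\colon R\to R$ is $K$-equivariantly homotopic to the
identity.
\end{theorem}

For projective $X$ part (i) follows from Simpson~\cite{Si1},~\cite{Si3}, and the
space $\cH$ below is taken from \cite[section~7]{Si3}. We give the proof in the
K\"ahler case, as we need its details for (ii).

We first recall the results to be used. A representation is \emph{semisimple} if
the Zariski closure of its image is reductive, or equivalently if its orbit in $R$
is closed (Richardson~\cite{Ri}). Embed $R$ equivariantly in a linear
representation of $G$ with a $K$-invariant norm, and let $\cK\subseteq R$ be the
Kempf--Ness set of points of minimal norm in their orbit. By Neeman~\cite{Ne} and
Schwarz~\cite{Sc}:

\pitem{(KN)} $\cK$ meets each closed orbit in one $K$-orbit and meets no other
orbit. The map $\cK\to M$ is proper. There is a $K$-equivariant deformation
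retraction of $R$ onto $\cK$, and the retraction $r\colon R\to\cK$ commutes with the
projections to $M$.

\smallskip
Let $\wti X$ be the universal covering, with base point $\wti x_0$, and let
$o\in G/K$ be the identity coset. A map $f\colon\wti X\to G/K$ has a lift
$g\colon\wti X\to G$, and we write
\begin{equation}\label{mc}
g^{-1}dg=A+\Phi,\qquad A\in\Omega^1(\wti X,\fk),\quad\Phi\in\Omega^1(\wti X,\fp).
\end{equation}
The Maurer--Cartan equation reads $F_A+\frac12[\Phi,\Phi]=0$, $d_A\Phi=0$, and $f$
is harmonic if and only if $d_A^*\Phi=0$. The following are due to
Corlette~\cite{Co} and Sampson~\cite{Sa}; see also \cite[section~1]{Si1}.

\pitem{(H1)} A $\rho$-equivariant harmonic map $\wti X\to G/K$ exists if and only
if $\rho$ is semisimple. These maps minimize the energy among equivariant maps, and
they form one orbit under $G_\rho$. Any two of them are at constant distance, and
the geodesic homotopy between them consists of harmonic maps.

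\pitem{(H2)} For an equivariant harmonic map we have $d_A(\Phi\circ J)=0$, and
$[\Phi,\Phi]$ is of type $(1,1)$.

\begin{definition}
Let $\cH\subseteq R$ be the set of those $\rho$ for which there is a
$\rho$-equivariant harmonic map $f_\rho$ with $f_\rho(\wti x_0)=o$.
\end{definition}

By (H1) the map $f_\rho$ is unique.

\begin{lemma}\label{orbits}
The set $\cH$ meets each closed orbit in one $K$-orbit and meets no other orbit.
For $\rho\in\cH$, every compact subgroup of $G_\rho$ is conjugate to a subgroup of
$K_\rho$.
\end{lemma}

\begin{proof}
For $\rho$ semisimple let $C\subseteq G/K$ be the set of values at $\wti x_0$ of the
$\rho$-equivariant harmonic maps. By (H1) it is non-empty and convex, and $G_\rho$
acts transitively on it. It is closed, because the closed subgroup $G_\rho$ acts
properly on $G/K$. Now $h^{-1}\rho h\in\cH$ if and only if $ho\in C$, that is, if and
only if $h$ lies in a certain double coset $G_\rho h_0K$. This proves the first
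statement. A compact subgroup of $G_\rho$ has a fixed point in $C$ by Cartan's
theorem. If $\rho\in\cH$ then $C=G_\rho\,o$, and the second statement follows.
\end{proof}

\begin{lemma}\label{proper}
The projection $\cH\to M$ is proper, and $\rho\mapsto f_\rho$ is continuous for the
topology of smooth convergence on compact sets.
\end{lemma}

\begin{proof}
Choose $\psi\ge0$ in $C_c^\infty(\wti X)$ with $\sum_\gamma\psi(\gamma^{-1}x)=1$. For
$\rho\in R$, the barycentre of the points $\rho(\gamma)o$ with weights
$\psi(\gamma^{-1}x)$ defines a smooth $\rho$-equivariant map, whose energy is
bounded when $\rho$ stays in a compact set.

Let $\rho_i\in\cH$ be a sequence with bounded image in $M$. By (KN) the $\rho_i$ are
conjugate to elements of a compact subset of $R$. The minimal energy is invariant
under conjugation, so the energies of the maps $f_{\rho_i}$ are bounded. Since $G/K$
has non-positive curvature, the Bochner inequality of Eells--Sampson~\cite{ES}
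bounds $\sup|df_{\rho_i}|$ in terms of the energy. As $f_{\rho_i}(\wti x_0)=o$,
elliptic regularity shows that a subsequence converges smoothly on compact sets to
a harmonic map $f$ with $f(\wti x_0)=o$. The points
$\rho_i(\gamma)o=f_{\rho_i}(\gamma\wti x_0)$ are bounded for each $\gamma$, so a
further subsequence of the $\rho_i$ converges to some $\rho\in R$. Then $f$ is
$\rho$-equivariant, that is, $\rho\in\cH$ and $f=f_\rho$. This proves properness.
Applied to the subsequences of a convergent sequence in $\cH$, it also proves
continuity, because $f_\rho$ is unique.
\end{proof}

\begin{proposition}\label{retract}
The inclusion $\cH\subseteq R$ is a $K$-equivariant homotopy equivalence, and
$\cH/K\to M$ is a homeomorphism.
\end{proposition}

\begin{proof}
The second statement follows from Lemmas~\ref{orbits} and~\ref{proper}. For the
first it suffices, by (KN), to show that $r\colon\cH\to\cK$ is a homeomorphism. This
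map is continuous and proper, since both spaces are proper over $M$. So we need only
check that it is bijective on each fibre over $M$.

On the fibre through $\rho\in\cH$ it is the projection $K/K_\rho\to K/K_{r(\rho)}$
given by the inclusion $K_\rho\subseteq K_{r(\rho)}$. The representations $\rho$ and
$r(\rho)$ lie in the same closed orbit, so $K_{r(\rho)}$ is conjugate to a compact
subgroup of $G_\rho$. By Lemma~\ref{orbits} it is then isomorphic to a closed
subgroup of $K_\rho$. Comparing dimensions and numbers of components, we get
$K_\rho=K_{r(\rho)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{symmetry}]
For $\rho\in\cH$ let $g$ be the lift of $f_\rho$ with values in $\exp\fp$. Then
$g(\wti x_0)=1$, and
\begin{equation}\label{equiv}
g(\gamma x)=\rho(\gamma)\,g(x)\,k_\gamma(x),\qquad\gamma\in\Gamma,
\end{equation}
for certain maps $k_\gamma\colon\wti X\to K$. With $A$ and $\Phi$ as in \eqref{mc},
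put
\[
\Phi_t=\Phi\circ e^{tJ}=\cos t\cdot\Phi+\sin t\cdot\Phi\circ J,\qquad t\in\R/2\pi\Z .
\]
By (H2) we have $d_A\Phi_t=0$ and $[\Phi_t,\Phi_t]=[\Phi,\Phi]$. Thus $A+\Phi_t$
satisfies the Maurer--Cartan equation, and there is a unique map
$g_t\colon\wti X\to G$ with
\[
g_t^{-1}dg_t=A+\Phi_t,\qquad g_t(\wti x_0)=1 .
\]
The deck transformations are holomorphic. So \eqref{equiv} shows that
$\gamma^*(A+\Phi_t)$ is the gauge transform of $A+\Phi_t$ by $k_\gamma$. It follows
that
\[
g_t(\gamma x)=\rho_t(\gamma)\,g_t(x)\,k_\gamma(x)
\]
for a unique homomorphism $\rho_t\colon\Gamma\to G$. By the K\"ahler identities
$d_A^*\Phi_t$ is, up to sign, the contraction of $d_A(\Phi_t\circ J)=0$ with the
K\"ahler form. Hence $g_to$ is a $\rho_t$-equivariant harmonic map, and
$\rho_t\in\cH$.

The representation $\rho_t$ is unchanged if $g$ is replaced by any other lift with
$g(\wti x_0)=1$. Using the lift $g_s$ for $\rho_s$, we get $(\rho_s)_t=\rho_{s+t}$.
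Using the lift $kgk^{-1}$ for $k\rho k^{-1}$, we see that this action of
$\R/2\pi\Z$ on $\cH$ commutes with $K$. It is continuous by Lemma~\ref{proper} and
the continuous dependence of solutions of ordinary differential equations on their
coefficients. Finally
\[
A+\Phi_\pi=A-\Phi=\sigma(A+\Phi),
\]
so $g_\pi=\sigma\circ g$. Applying $\sigma$ to \eqref{equiv} gives
$\rho_\pi=\sigma\circ\rho$.

Now (i) follows since $\cH/K=M$. Also $\rho_t$, $0\le t\le\pi$, is a $K$-equivariant
homotopy from the inclusion $\iota\colon\cH\to R$ to $\sigma\circ\iota$. As $\iota$
is a $K$-equivariant homotopy equivalence, (ii) follows.
\end{proof}

\begin{lemma}\label{stable}
The circle action preserves each of the subvarieties $S$ in
Theorem~\ref{thmB}\,{\rm(ii)}.
\end{lemma}

\begin{proof}
It suffices to treat the three kinds of generating subsets.

Let $M'\subseteq M$ be the set of points at which $M$ is a topological manifold. It
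contains the smooth locus. A connected manifold stays connected when a closed subset
of codimension at least $2$ is removed, so the smooth locus is dense and connected in
each connected component of $M'$. Hence the irreducible components of $M$ are exactly
the closures of the connected components of $M'$. They are therefore preserved by any
continuous action of a connected group.

A semisimple representation is irreducible if and only if $G_\rho$ has the dimension
of the centre of $G$. For $\rho\in\cH$ the group $G_\rho$ is reductive with maximal
compact subgroup $K_\rho$, so $\dim_\C G_\rho=\dim_\R K_\rho$. Since the action
commutes with $K$, we have $K_{\rho_t}=K_\rho$.

Lastly, the action leaves the holomorphic bundle defined by $A^{0,1}$ unchanged and
multiplies the Higgs field $\theta=\Phi^{1,0}$ by $e^{it}$. The group
$H^i(X,V_\rho)$ is isomorphic to the hypercohomology of the complex
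$(V\otimes\Omega^\bullet_X,\theta)$ by \cite[section~2]{Si1}, and the complexes for
$\theta$ and $e^{it}\theta$ are isomorphic.
\end{proof}

\section{Unitarity and the mixed Hodge structure}\label{four}

We can now prove the two theorems.

\begin{proof}[Proof of Theorem~\ref{thmA}]
Take $G=\GL_N(\C)$ and $K=\Un(N)$, so that $\sigma(h)=(h^*)^{-1}$. By \eqref{borel}
and Theorem~\ref{symmetry}\,(ii), the involution $\sigma$ of $R_m$ is homotopic to
the identity. The class $v$ of Proposition~\ref{class} therefore satisfies
$v=\sigma^*v=-v$. Hence $v=0$, and $\Im\Lambda_\xi(Q,E)=f^*v=0$.
\end{proof}

By a \emph{real structure} on a complex variety $S$ we mean an involution $\sigma$
of the space $S$ which is an algebraic isomorphism from $S$ to the complex conjugate
variety $\overline S$.

\begin{lemma}\label{hodge}
Let $\sigma$ be a real structure on $S$, and let $H$ be $H^k(S,\Q)$ or
$H^k_c(S,\Q)$. If $\sigma$ acts trivially on $H$, then $H$ is split Tate.
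\end{lemma}

\begin{proof}
The varieties $S$ and $\overline S$ have the same underlying space, and their mixed
Hodge structures~\cite{De} differ by the exchange of $F$ and $\overline F$. By
functoriality, the complex linear extension of $\sigma^*$ therefore maps $F^p$ onto
$\overline F{}^p$. As this map is the identity,
\[
F^p=\overline F{}^p\qquad\hbox{for all }p .
\]
On $\gr^W_wH_\C$ the subspaces $F^p$ and $\overline F{}^{w-p+1}=F^{w-p+1}$ are
complementary. For $2p>w$ the first is contained in the second, so it is zero and
the second is everything. Thus $\gr^W_wH=0$ for $w$ odd, and $\gr^W_{2p}H$ is of type
$(p,p)$. It follows that
\[
H_\C=\bigoplus_p\,(F^p\cap W_{2p}),
\]
and that this decomposition splits both filtrations. Each summand is stable under
complex conjugation, so it is defined over $\R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The involution $\sigma$ of $G$ is a real structure, and it induces real structures on
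$R$ and $M$. By Theorem~\ref{symmetry}\,(ii) it acts trivially on $H^*(R)$.

Let $S\subseteq M$ be any locally closed subvariety preserved by the circle action,
for instance $M$ itself or one of those in Lemma~\ref{stable}. By
Theorem~\ref{symmetry}\,(i), $\sigma$ preserves $S$, and the action gives a homotopy
$S\times[0,\pi]\to S$ from the identity to $\sigma$. This homotopy is proper, because
the circle is compact. Hence $\sigma$ acts trivially on both $H^*(S)$ and
$H^*_c(S)$. In all cases Lemma~\ref{hodge} applies.
\end{proof}

\begin{remarks}
\pitem{1.} The homotopy in Theorem~\ref{symmetry}\,(ii) need not be proper, and we
make no claim about $H^*_c(R)$. This is why Corollary~\ref{corC}\,(ii) counts only
semisimple representations.
\pitem{2.} The circle action depends on the K\"ahler structure, whereas $\sigma$ and
all the conclusions about $R$ and $M$ themselves depend only on the group $\Gamma$.
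\end{remarks}

\section{Holomorphic forms and point counts}\label{five}

In this section we deduce Corollary~\ref{corC} from the statements about compact
supports in Theorem~\ref{thmB}.

\begin{proof}[Proof of Corollary~\ref{corC}\,{\rm(i)}]
Let $S$ be the component and $d$ its dimension, and let $U$ be a dense open subset
common to $S$ and $Y$. For a variety of dimension $<d$ we have $\gr_F^dH^*_c=0$. The
exact sequences of the pairs $(S,U)$ and $(Y,U)$ thus give isomorphisms
\[
\gr_F^d\gr_k^WH^k_c(S)\cong\gr_F^d\gr_k^WH^k_c(U)\cong H^{k-d}(Y,\Omega^d).
\]
By Theorem~\ref{thmB} the left side vanishes unless $k=2d$. Serre duality and Hodge
symmetry now give $H^0(Y,\Omega^p)=0$ for $p>0$. The last assertion follows, since
holomorphic forms pull back injectively under dominant rational maps of smooth
projective varieties.
\end{proof}

The passage from Hodge numbers to eigenvalues of Frobenius is known (compare
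Kisin--Lehrer~\cite{KL}). We include a proof of the form we need. Here $\Fr_p$ is the
geometric Frobenius.

\begin{proposition}\label{count}
Let $S$ be a scheme of finite type over $\Z$ such that $\gr^W_wH^*_c(S(\C))$ is zero
for $w$ odd and of type $(j,j)$ for $w=2j$. Then there are integer valued class
functions $\chi_j$ on a finite quotient of $\Gal(\overline\Q/\Q)$ such that
\[
\#S(\F_{p^a})=\sum_j\chi_j(\Fr_p^a)\,p^{aj}
\]
for almost all primes $p$ and all $a\ge1$.
\end{proposition}

\begin{proof}
Choose a compactification of $S_\Q$ and a cubical hyperresolution~\cite{GN} of the
pair consisting of the compactification and its boundary. This gives a bounded complex
$Y_\bullet$ of smooth projective varieties over $\Q$, whose differentials are signed
sums of morphisms. In the Betti, de~Rham and \'etale theories, the groups
$\gr^W_wH^*_c(S)$ are the cohomology groups of the complex $H^w(Y_\bullet)$.

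Fix a prime $l$, and define a continuous class function on $\Gal(\overline\Q/\Q)$ by
\[
\chi_j(g)=\sum_k(-1)^k\Tr\big(g\mid\gr^W_{2j}H^k_c(S_{\overline\Q},\Q_l)(j)\big).
\]
The Grothendieck trace formula gives the asserted point count for almost all $p$. It
remains to show that $\chi_j$ is locally constant with integer values.

Let $p\ne l$ be a prime of good reduction for all the $Y_i$. Let $A_p$ be the set of
numbers which have non-zero multiplicity in the alternating sum, over $i$, of the
eigenvalues of $\Fr_p$ on $H^{2j}(Y_i)$. By the Weil conjectures and
Katz--Messing~\cite{KaM}, the characteristic polynomials have integer coefficients and
are the same in $l$-adic and crystalline cohomology. So $A_p$ is a Galois stable set of
algebraic integers, of degree bounded independently of $p$, and each $\alpha\in A_p$
satisfies $\alpha\overline\alpha=p^{2j}$.

By the crystalline comparison theorem (Faltings~\cite{Fa}), the cohomology groups of
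the complex $H^{2j}_{\rm cris}(Y_\bullet)$ are weakly admissible filtered
$\varphi$-modules. By hypothesis their Hodge filtration jumps only at $j$, so all
their slopes equal $j$. Every $\alpha\in A_p$ occurs in one of these groups. Since
$A_p$ is Galois stable, $\alpha/p^j$ is a unit at every place above $p$. It is a unit
at the other finite places, and has absolute value $1$ at the infinite places, because
$\alpha\overline\alpha=p^{2j}$. By Kronecker's theorem $\alpha/p^j$ is a root of unity,
and its order is bounded independently of $p$.

Thus $\chi_j(\Fr_p)$ is a rational number which is a signed sum of a bounded number of
roots of unity of bounded order. These values are integers and form a finite set. By
the Chebotarev density theorem and continuity, $\chi_j$ takes its values in the same
finite set, so it is locally constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corC}\,{\rm(ii)}]
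Let $S$ be the quotient of the scheme $\Hom(\Gamma,\GL_N)$ by $\GL_N$ over $\Z$. It is
of finite type, and its geometric points are the closed orbits
(Seshadri~\cite{Se}), that is, the isomorphism classes of semisimple representations.
The centralizer of a semisimple representation is a product of general linear groups,
hence connected. By Lang's theorem $S(\F_q)$ is therefore the set of isomorphism classes
of semisimple representations over $\F_q$. Since $S(\C)=M$, the result follows from
Theorem~\ref{thmB} and Proposition~\ref{count}.
\end{proof}

\section{Examples}\label{six}

We end with two illustrations of the results, and three examples showing that the
hypotheses cannot be dropped.

\begin{example}
Let $G=\C^*$. Then $M=\Hom(\Gamma,\Un(1))\times H^1(X,\R)$, and $\sigma$ is the map
$\chi\mapsto1/\overline\chi$, which acts as $-1$ on the second factor. The circle acts
on $H^1(X,\R)$ through the complex structure given by the Hodge decomposition. In this
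case $M$ is a finite union of algebraic tori, and Theorem~\ref{thmB}\,(ii) agrees with
the description of the jump loci as translated subtori.
\end{example}

\begin{example}
Let $X$ be a closed surface. Theorem~\ref{thmB} applies to the singular character
variety $\Hom(\pi_1X,G)/\!/G$ for every connected reductive $G$, including the
exceptional groups. No generators for the cohomology and no desingularization are
needed.
\end{example}

\begin{example}
\emph{The bound $\ell<n$ in Theorem~\ref{thmA} is sharp.} Let $X$ be a complex torus
and $\xi$ a real subtorus of dimension $n+1$, on which $x_1,\dots,x_{n+1}$ restrict to
angular coordinates. For $z\in\C^{n+1}$ give the trivial line bundle the flat
connection $d-2\pi i\sum z_j\,dx_j$. For $Q=C_1^{n+1}$ we have $\ell=n$, and the
curvature of the gerbe is
\[
\pm(n+1)!\;dz_1\wedge\dots\wedge dz_{n+1},
\]
whose imaginary part is not zero. This is a complex form of the torus families in
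\cite[section~7]{DK}.
\end{example}

\begin{example}
\emph{Theorem~\ref{thmA} fails without the K\"ahler condition, for every $\ell$.} Let
$W$ be a closed oriented hyperbolic $3$-manifold and $V\to W$ the flat
$\SL_2(\C)$-bundle given by a lift of its holonomy. Let $T$ be a real torus of
dimension $\ell$, let $Z$ be the dual torus, and let $\mathcal L\to T\times Z$ be the
Poincar\'e bundle with its unitary connection. Put $X=W\times T$ and
$E=V\otimes\mathcal L$. Take $\xi=[X]$ and $Q=(\ell+2)!\,{\rm ch}_{\ell+2}$, so that
$n=\ell+1$. The differential Chern character is multiplicative, so
$\langle\Im\Lambda_\xi(Q,E),[Z]\rangle$ is a non-zero universal multiple of
\[
{\rm vol}(W)\int_{T\times Z}c_1(\mathcal L)^\ell=\pm\,\ell!\;{\rm vol}(W)\ne0 .
\]
\end{example}

\begin{example}
\emph{Theorem~\ref{thmB} fails for $3$-manifold groups.} The $\SL_2(\C)$-character
variety of the figure eight knot group has a component which is a curve of genus one
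(see \cite{MPV}). Its first cohomology has a part of type $(1,0)$, so neither
Theorem~\ref{thmB}\,(ii) nor Corollary~\ref{corC}\,(i) holds for this group.
\end{example}

\end{document}
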